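\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\upshape(\alph*)}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\tribar}[1]{\mathopen{|\kern-1.5pt|\kern-1.5pt|}#1\mathclose{|\kern-1.5pt|\kern-1.5pt|}}
\renewcommand{\epsilon}{\varepsilon}

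\begin{document}

\title{Zero-Entropy Lyapunov Maximizing Measures\\ for Analytic Cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Over an expanding map, the average of a $C^\infty$ function can be maximized by a single invariant measure of positive entropy. Jenkinson asked whether a real-analytic function can behave in this way, and Bochi raised the corresponding problem for Lyapunov exponents. A negative answer was known for scalar functions on the circle. We obtain it for every real-analytic linear cocycle over every real-analytic expanding map of a closed manifold. More precisely, measures of zero entropy are dense among the Lyapunov maximizing measures. No bunching, irreducibility, domination or genericity is assumed. The starting point is an extremal seminorm of Barabanov type on a space of analytic sections.
\end{abstract}

\section{Introduction}

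\subsection{Lyapunov maximizing measures}

Let $M$ be a closed connected real-analytic manifold of positive dimension. Let $T\colon M\to M$ be a real-analytic map that is \emph{expanding}: for some Riemannian metric and some $\lambda<1$, we have $\|DT(v)\|\ge\lambda^{-1}\|v\|$ for all tangent vectors $v$. Let $\E$ be a real-analytic vector bundle of rank $d$ over $M$. An \emph{analytic cocycle} over $T$ is a real-analytic map $\Phi\colon\E\to\E$ that restricts to a linear isomorphism $\Phi_x\colon\E_x\to\E_{Tx}$ on every fiber. Any analytic function $M\to GL(d,\R)$ defines such a cocycle on the product bundle. Another example is the derivative $DT$.

The \emph{top Lyapunov exponent} of a $T$-invariant probability measure $\mu$, and the \emph{maximal exponent} of $\Phi$, are
\[
\chi_1(\Phi,\mu)\coloneqq\lim_{n\to\infty}\frac1n\int\log\|\Phi^n_x\|\,d\mu(x),
\qquad
\beta(\Phi)\coloneqq\sup_\mu\chi_1(\Phi,\mu).
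\]
A measure that attains the supremum is \emph{Lyapunov maximizing}. Since $\chi_1(\Phi,\cdot)$ is affine and upper semicontinuous, these measures form a nonempty compact convex set $\cM_{\max}(\Phi)$, whose extreme points are ergodic. Furthermore (see \cite[Appendix~A]{MoMather}),
\begin{equation}\label{e.beta}
\beta(\Phi)=\lim_{n\to\infty}\frac1n\log\sup_x\|\Phi^n_x\|.
\end{equation}
If $d=1$ and $\Phi_x$ is multiplication by $e^{f(x)}$, then $\chi_1(\Phi,\mu)=\int f\,d\mu$, and we are maximizing Birkhoff averages.

This paper is about the following problem. \emph{If an analytic cocycle has only one Lyapunov maximizing measure, can that measure have positive entropy?} In the $C^\infty$ category it can (Example~\ref{ex.smooth}).

\subsection{Previous results}

For Birkhoff averages over the doubling map, the question is Problem~3.12 in Jenkinson's survey \cite{Jenkinson}. It was suggested by the theorem of Bousch \cite{Bousch} that trigonometric polynomials of degree one have Sturmian maximizing measures. Gao and Shen \cite{GaoShen} solved it for analytic expanding maps of the circle: unless the analytic function $f$ is cohomologous to a constant, all its maximizing measures have zero entropy. Their argument is a one-dimensional transversality argument, and their dichotomy is false on the $2$-torus (Example~\ref{ex.torus}).

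Much more is known about \emph{typical} functions. Generic H\"older functions have maximizing measures of zero entropy (Morris \cite{MoEntropy}), and in fact periodic ones (Contreras \cite{Contreras}). For probabilistic notions of typicality, see \cite{GSZ,HKL}. Results of this kind do not constrain an individual function.

Now let $d>1$. In \cite[\S3]{BochiICM}, Bochi asks how complex a unique Lyapunov maximizing measure can be, when the cocycle ranges over a given regularity class. Zero entropy was proved by Bochi and Rams \cite{BochiRams} for two-dimensional one-step cocycles that satisfy domination and non-overlapping conditions; see also \cite{Mohammadpour}. As far as we know, the problem for analytic cocycles has been open whenever $d>1$ or $\dim M>1$.

The main structural tool for $d>1$ is the \emph{extremal norm}, a norm that no step of the cocycle expands by more than $e^{\beta(\Phi)}$. For finite sets of matrices it goes back to Barabanov \cite{Barabanov}. Bochi and Garibaldi \cite{BG} constructed such norms for irreducible and strongly fiber-bunched cocycles. They measure a vector by the largest normalized growth found on its local unstable set, and then show that the top Oseledets vectors of a maximizing measure are \emph{calibrated}, that is, expanded by exactly $e^{\beta(\Phi)}$ at every step. We build on this idea.

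\subsection{The main result}

\begin{theorem}\label{t.main}
Let $\Phi$ be an analytic cocycle over an analytic expanding map $T$ of a closed manifold. Then the measures of zero entropy are dense in $\cM_{\max}(\Phi)$.

In particular, some ergodic Lyapunov maximizing measure has zero entropy, and a unique Lyapunov maximizing measure always has zero entropy.
\end{theorem}

Starting from an ergodic maximizing measure $\mu$, the proof constructs nearby maximizing measures of small entropy. It has three steps.

First we calibrate $\mu$. Without bunching there are no holonomies, so we replace the unstable sets of \cite{BG} by analytic sections of the bundle, and construct an extremal seminorm on these. It assigns to almost every past an analytic section, and to almost every future a covector, in such a way that the two pair to $\pm1$.

Next, to each future we attach its \emph{contact set}. This is an analytic set of covectors that pair to $\pm1$ with the sections of all the pasts of that future. Orbits with the same contact set can exchange their futures at no cost. By analyticity, finitely many random pasts determine the contact set. Since a past of length $n$ carries only $o(n)$ information about the future, the family of contact sets has dimension zero. Hence all the entropy of $\mu$ comes from free choices among equally good continuations.

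Finally we remove these choices. Contact sets are moved around by an amenable group, so the graph of possible transitions can be cut into finite pieces with small loss. In each piece we reroute the measure along a forest.

Some other ingredients have precedents. Rank-one projections that arise as limits of long products appear in work of Morris \cite{MoRapid}. Proposition~\ref{p.entropy} is in the spirit of the relations between entropy and dimension in \cite{LY,FengHu}. The removal of cycles from a measurable flow on a hyperfinite graph is used by Bowen, Kun and Sabok \cite{BKS} to construct matchings.

\subsection{Consequences}

Let $T$ be as in Theorem~\ref{t.main}.
\begin{itemize}
\item Every analytic function has an ergodic maximizing measure of zero entropy. So Jenkinson's question has a negative answer in all dimensions (Corollary~\ref{c.Birkhoff}).
\item The strongest and the weakest asymptotic expansion rates of $T$ are both attained by ergodic measures of zero entropy (Corollary~\ref{c.derivative}).
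\item After a generic analytic rescaling, any analytic cocycle has exactly one Lyapunov maximizing measure, and its entropy is zero (Corollary~\ref{c.generic}).
\end{itemize}

\subsection{Organization of the paper}

Section~\ref{s.setting} translates the problem into symbolic dynamics and operators on sections. The extremal seminorm is constructed in Section~\ref{s.norm}, and contact sets are studied in Section~\ref{s.contact}. Section~\ref{s.reroute} completes the proof of the theorem, and Section~\ref{s.app} derives the corollaries. Routine proofs are deferred to Appendix~\ref{s.technical}. Appendix~\ref{s.examples} contains examples and describes two cases that we do not settle.

\section{The analytic setting}\label{s.setting}

\subsection{Coding}

Let $\pi\colon\tilde M\to M$ be the universal covering, with deck group $\Gamma$, and let $\tilde T$ be a lift of $T$. Then $\tilde T$ is a diffeomorphism whose inverse is a $\lambda$-contraction, $\tilde M$ is diffeomorphic to a Euclidean space, and $\Gamma$ has polynomial growth \cite{Shub1,Shub2}. The group $\Gamma$ acts on the pulled-back bundle $\tilde\E$. The cocycle lifts to an automorphism $\tilde\Phi$ of $\tilde\E$ that covers $\tilde T$, and $\tilde\Phi\Gamma\tilde\Phi^{-1}\subseteq\Gamma$.

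\begin{lemma}\label{l.amenable}
The group $G$ of automorphisms of $\tilde\E$ generated by $\Gamma$ and $\tilde\Phi$ is amenable.
\end{lemma}

\begin{proof}
The groups $\tilde\Phi^{-n}\Gamma\tilde\Phi^n$ are amenable and increase with $n$. Their union is a normal subgroup of $G$ with cyclic quotient.
\end{proof}

Since $\tilde M$ is contractible, we can fix an analytic trivialization $\tilde\E=\tilde M\times\R^d$. Let $b$ be the number of preimages of a point under $T$, and let $\cA\coloneqq\{1,\dots,b\}$. Choose representatives $\gamma_a$, $a\in\cA$, of the right cosets of $\tilde T\Gamma\tilde T^{-1}$ in $\Gamma$, and put $\tau_a\coloneqq\tilde T^{-1}\gamma_a$. The points $\pi(\tau_az)$ are then the preimages of $\pi(z)$. Define analytic maps $A_a\colon\tilde M\to GL(d,\R)$ by
\[
\gamma_a^{-1}\tilde\Phi\,(\tau_az,v)=(z,A_a(z)v).
\]
Extend this notation to words $w\in\cA^n$ by the rules
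\[
\tau_{uv}\coloneqq\tau_u\circ\tau_v,\qquad A_{uv}(z)\coloneqq A_v(z)A_u(\tau_vz).
\]
Let $B_R\subset\tilde M$ be the closed ball of radius $R$ about a fixed point. Fix $R_0>0$ such that
\begin{equation}\label{e.absorb}
\tau_a(B_{R+1})\subseteq B_R\quad\text{for all $a\in\cA$ and $R\ge R_0$,}
\end{equation}
and write $B\coloneqq B_{R_0}$.

Let $\sigma$ be the shift on $\Sigma\coloneqq\cA^\Z$. For $\omega\in\Sigma$ we write $\omega_{[i,j)}\coloneqq\omega_i\cdots\omega_{j-1}$. The \emph{past} of $\omega$ is $\omega^-\coloneqq(\omega_i)_{i<0}$, and its \emph{future} is $\omega^+\coloneqq(\omega_i)_{i\ge0}$. Put
\[
x(\omega)\coloneqq\lim_{n\to\infty}\tau_{\omega_{[0,n)}}(z)\in B,
\qquad
A^n(\omega)\coloneqq A_{\omega_{[0,n)}}\big(x(\sigma^n\omega)\big).
\]
The map $\pi\circ x$ is a semiconjugacy from $\sigma$ to $T$. It is onto, because its image is compact and contains the full backward orbit of each of its points. The matrix $A^n(\omega)$ represents $\Phi^n$ at the point $\pi(x(\omega))$.

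From now on we work with invariant measures on $\Sigma$ and with the cocycle $(A^n)$, and we drop $\Phi$ from the notation. The Lyapunov exponents of $\mu$ are $\chi_1(\mu)\ge\dots\ge\chi_d(\mu)$, with the convention that $\chi_2=-\infty$ if $d=1$.

\subsection{Reduction to a simple top exponent}

Here is the statement that we will actually prove.

\begin{theorem}\label{t.approx}
Suppose that $\beta=0$, and let $\mu$ be an ergodic measure on $\Sigma$ with $\chi_1(\mu)=0>\chi_2(\mu)$. Then every weak-star neighborhood of $\mu$ contains Lyapunov maximizing measures of arbitrarily small entropy.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t.main} from Theorem~\ref{t.approx}]
Let $\cM$ be the set of Lyapunov maximizing measures on $\Sigma$. Take an ergodic $\mu\in\cM$, and let $k$ be the multiplicity of its top exponent. The analytic cocycle $e^{-k\beta}\Lambda^k\Phi$ has top exponent $\chi_1+\dots+\chi_k-k\beta\le0$ at every measure. Together with $\mu$, it satisfies the hypotheses of Theorem~\ref{t.approx}, and all its maximizing measures belong to $\cM$.

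So for each $\epsilon>0$, the closure of $\cM_\epsilon\coloneqq\{\nu\in\cM: h(\nu)<\epsilon\}$ contains every extreme point of $\cM$. Entropy is affine and upper semicontinuous on the shift. Hence $\cM_\epsilon$ is convex and open in $\cM$, and it is dense by the Krein--Milman theorem. By Baire's theorem, the measures of zero entropy are dense in $\cM$.

The projection to $M$ is continuous, maps $\cM$ onto $\cM_{\max}(\Phi)$, and does not increase entropy. This proves density. Almost every ergodic component of a maximizing measure of zero entropy is again maximizing and of zero entropy, which gives the remaining assertions.
\end{proof}

\emph{Until the end of Section~\ref{s.reroute} we assume that $\beta=0$, and $\mu$ is as in Theorem~\ref{t.approx}.} Let $h$ be the entropy of $\mu$, and let $H_n$ be the Shannon entropy of the random word $\omega_{[0,n)}$. Recall that
\begin{equation}\label{e.Hn}
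H_n=nh+o(n),\qquad H\big(\omega_{[-n,0)}\mid\omega^+\big)=nh.
\end{equation}
We will also use an elementary inequality. If $U$ is a random variable with finitely many values and $Y$ is any random variable, then
\begin{equation}\label{e.info}
\mathbf E\,\bigg|\log\frac{\Prob(U\mid Y)}{\Prob(U)}\bigg|\le H(U)-H(U\mid Y)+2,
\end{equation}
where the probabilities are those of the observed value of $U$. Indeed, the logarithm $\ell$ has mean $H(U)-H(U\mid Y)$, and its negative part has mean at most $\mathbf E\,e^{-\ell}\le1$.

\subsection{Operators on sections}

Embed $\tilde M$ in a complexification \cite{WB}. Equip it with a conjugation-invariant Hermitian metric that extends the Riemannian one. Fix $\lambda_1\in(\lambda,1)$, and let $\Omega$ be the open $\epsilon$-neighborhood of $B$ in the complexification. For $\epsilon$ small, the maps $\tau_a$ and $A_a$ extend holomorphically to a neighborhood of $\overline\Omega$, where $\|D\tau_a\|\le\lambda_1$ and $A_a$ is invertible. In particular, $\tau_a(\Omega)$ is relatively compact in $\Omega$.

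Let $\cH$ be the real Hilbert space of square-integrable holomorphic maps $\zeta\colon\Omega\to\mathbb C^d$ that are real at real points. For each nonempty word $w$, put
\[
(L_w\zeta)(z)\coloneqq A_w(z)\,\zeta(\tau_wz),
\qquad
g(w)\coloneqq\log\sup_{z\in\Omega}\|A_w(z)\|.
\]
The operators $L_w$ are compact and injective, and $L_{uv}=L_vL_u$. We write $L^n_\omega\coloneqq L_{\omega_{[0,n)}}$. There is a constant $C_0$ such that
\begin{equation}\label{e.g}
\|L_w\|\le C_0\,e^{g(w)},\qquad |g(w)|\le C_0|w|,\qquad g(uv)\le g(u)+g(v).
\end{equation}
The next two propositions say that passing to sections does not affect the top exponent. They are proved in Appendix~\ref{s.technical}.

\begin{proposition}\label{p.growth}
We have $\max_{|w|=n}g(w)\le o(n)$. In particular, each $L_w$ has spectral radius at most $1$. Moreover, for every invariant measure $\nu$ on $\Sigma$,
\[
\lim_{n\to\infty}\frac1n\int g(\omega_{[0,n)})\,d\nu\le\chi_1(\nu).
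\]
\end{proposition}

\begin{proposition}\label{p.Oseledets}
There are $\kappa>0$ and measurable families $\hat\xi_\omega\in\cH$, $\hat y_\omega\in\cH^*$, $\rho(\omega)\in\R\smallsetminus\{0\}$, with $\int\log|\rho|\,d\mu=0$, such that on an invariant set of full measure:
\begin{enumerate}
\item $\|\hat\xi_\omega\|=\hat y_\omega(\hat\xi_\omega)=1$, $\ L_{\omega_0}\hat\xi_\omega=\rho(\omega)\hat\xi_{\sigma\omega}$, and $\hat y_{\sigma\omega}L_{\omega_0}=\rho(\omega)\hat y_\omega$;
\item the projection $\Pi_\omega\coloneqq\hat\xi_\omega\otimes\hat y_\omega$ satisfies $\|L^n_\omega(I-\Pi_\omega)\|\le e^{-2\kappa n}$ for all sufficiently large $n$;
\item the line $\R\hat\xi_\omega$ depends only on $\omega^-$, and $\ker\hat y_\omega$ depends only on $\omega^+$;
\item $\hat y_\omega(\zeta)$ depends only on the value of $\zeta$ at $x(\omega)$.
\end{enumerate}
\end{proposition}

\subsection{Two facts from analytic geometry}\label{ss.analytic}

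Let $P$ be a real-analytic manifold with a Riemannian distance $\dd$, and let $Q\subseteq P$ be compact. We need the following classical results.

\begin{itemize}
\item \emph{Noetherianity} \cite{Frisch}. Every family of analytic functions on $P$ contains a finite subfamily with the same common zeros in $Q$.
\item \emph{\L ojasiewicz inequality} \cite[\S6]{BM}. If $\psi$ is analytic on $P$, then for every sufficiently large integer $r$,
\[
\min\{1,\dd(q,\psi^{-1}(0))\}^r\le r\,|\psi(q)|\quad\text{for all }q\in Q.
\]
\end{itemize}

\section{Construction of an extremal seminorm}\label{s.norm}

\subsection{Existence and calibration}

No irreducibility is assumed, so our seminorm is allowed to take the values $0$ and $\infty$ at nonzero vectors.

\begin{theorem}\label{t.norm}
There is a lower semicontinuous seminorm $\tribar{\cdot}\colon\cH\to[0,\infty]$ that is extremal, in the sense that
\begin{equation}\label{e.extremal}
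\tribar{L_a\zeta}\le\tribar{\zeta}\quad\text{for all $a\in\cA$ and $\zeta\in\cH$.}
\end{equation}
Moreover, $\hat\xi_\omega$ and $\hat y_\omega$ have measurable rescalings $\xi_\omega$ and $y_\omega$ such that, on an invariant set of full measure:
\begin{enumerate}
\item $\tribar{\xi_\omega}=y_\omega(\xi_\omega)=1$, and $|y_\omega(\zeta)|\le\tribar{\zeta}$ for all $\zeta\in\cH$;
\item $L_{\omega_0}\xi_\omega=\pm\xi_{\sigma\omega}$ and $y_{\sigma\omega}L_{\omega_0}=\pm y_\omega$;
\item up to sign, $\xi_\omega$ depends only on $\omega^-$, and $y_\omega$ depends only on $\omega^+$.
\end{enumerate}
\end{theorem}

\begin{proof}
Write $\rho_n(\omega)\coloneqq\rho(\omega)\cdots\rho(\sigma^{n-1}\omega)$. Since $\log|\rho|$ has mean zero, the skew product that it defines on $\Sigma\times\R$ is conservative, by Atkinson's theorem \cite{Atkinson}. So if $\Xi$ is a measurable map from $\Sigma$ to a separable metric space, then for almost every $\omega$ there are $n_i\to\infty$ such that
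\begin{equation}\label{e.recurrence}
\Xi(\sigma^{n_i}\omega)\to\Xi(\omega)\quad\text{and}\quad|\rho_{n_i}(\omega)|\to1.
\end{equation}

Let $\mathcal S$ be the norm closure of the set of operators $\pm L_w$, where the empty word is allowed. It is a semigroup. Take $\Xi=\hat\xi$ in \eqref{e.recurrence}. By Proposition~\ref{p.Oseledets},
\[
L^{n_i}_\omega=\rho_{n_i}(\omega)\,\hat\xi_{\sigma^{n_i}\omega}\otimes\hat y_\omega+o(1),
\]
and therefore $\Pi_\omega\in\mathcal S$ for almost every $\omega$. A nonzero eigenvalue of a compact operator is an isolated point of its spectrum, so nearby operators have spectrum close to it. By Proposition~\ref{p.growth}, the compact elements of $\mathcal S$ thus have spectral radius at most $1$.

Choose $\omega_*$ such that $\Pi_{\omega_*}\in\mathcal S$ and $(\xi_*,y_*)\coloneqq(\hat\xi_{\omega_*},\hat y_{\omega_*})$ lies in the support of the distribution of $(\hat\xi_\omega,\hat y_\omega)$. Define
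\begin{equation}\label{e.formula}
\tribar{\zeta}\coloneqq\sup_w|y_*(L_w\zeta)|,
\end{equation}
the supremum being over all finite words. This seminorm is lower semicontinuous and satisfies \eqref{e.extremal}. By semicontinuity, it is not increased by any element of $\mathcal S$.

The rank-one operator $\Pi_\omega\Pi_{\omega_*}L_w$ belongs to $\mathcal S$, and its trace is $\hat y_\omega(\xi_*)\,y_*(L_w\hat\xi_\omega)$. This number therefore has modulus at most $1$. It follows that
\[
|y_*(\hat\xi_\omega)|\le\tribar{\hat\xi_\omega}\le|\hat y_\omega(\xi_*)|^{-1}.
\]
Since $y_*(\xi_*)=1$, the choice of $\omega_*$ shows that $N(\omega)\coloneqq\tribar{\hat\xi_\omega}$ is positive and finite on a set of positive measure. By \eqref{e.extremal},
\begin{equation}\label{e.subaction}
|\rho(\omega)|\,N(\sigma\omega)\le N(\omega).
\end{equation}
So the sets $\{N<\infty\}$ and $\{N=0\}$ are forward invariant. By ergodicity, $0<N<\infty$ almost everywhere. Now take $\Xi=N$ in \eqref{e.recurrence}. The sequence $|\rho_n(\omega)|N(\sigma^n\omega)$ is non-increasing, and it accumulates on its initial value $N(\omega)$. Hence \eqref{e.subaction} is an equality almost everywhere.

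Put $\xi_\omega\coloneqq\hat\xi_\omega/N(\omega)$ and $y_\omega\coloneqq N(\omega)\hat y_\omega$. Then (b) holds. So does (a), because
\[
|y_\omega(\zeta)|=\tribar{\Pi_\omega\zeta}\le\tribar{\zeta}.
\]
Finally, (a) shows that $\pm\xi_\omega$ is determined by the line that it spans. It also shows that $y_\omega$ has dual norm $1$, so $\pm y_\omega$ is determined by its kernel. Thus (c) follows from Proposition~\ref{p.Oseledets}(c).
\end{proof}

By Proposition~\ref{p.Oseledets}(d), there is a covector $\eta_\omega\in(\R^d)^*$ such that
\[
y_\omega(\zeta)=\eta_\omega\,\zeta(x(\omega)).
\]
Each $\xi_\omega$ extends analytically to the whole of $\tilde M$. Indeed, if $v=\omega_{[-l,0)}$, then
\begin{equation}\label{e.extension}
\xi_\omega(z)=\pm A_v(z)\,\xi_{\sigma^{-l}\omega}(\tau_vz),
\end{equation}
and the right-hand side is defined on any given ball once $l$ is large.

\subsection{Dependence on the past}

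Proposition~\ref{p.Oseledets} implies that the recent past nearly determines the \emph{direction} of $\xi_\omega$. Thanks to extremality, it nearly determines the normalization as well.

\begin{proposition}\label{p.Holder}
For all $R,\delta>0$ there is $K$ with the following property. For every sufficiently large $n$ there is a set $\Sigma_n$, with $\mu(\Sigma_n)\ge1-\delta$, such that whenever $\omega,\omega'\in\Sigma_n$ and $\omega_{[-n,0)}=\omega'_{[-n,0)}$,
\[
\sup_{B_R}|\xi_\omega|\le K
\quad\text{and}\quad
\min_\pm\,\sup_{B_R}|\xi_\omega\pm\xi_{\omega'}|\le Ke^{-2\kappa n}.
\]
\end{proposition}

\begin{proof}
Choose $K_0$ such that $\|\xi_\omega\|,\|y_\omega\|\le K_0$ outside a set of measure $\delta/3$. Consider the points $\omega$ for which these bounds hold both at $\omega$ and at $\sigma^{-n}\omega$, and for which
\[
\|L^n_{\sigma^{-n}\omega}(I-\Pi_{\sigma^{-n}\omega})\|\le e^{-2\kappa n}.
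\]
For large $n$ they form a set of measure at least $1-\delta$. Let $\omega$, $\omega'$ be two such points with $\omega_{[-n,0)}=\omega'_{[-n,0)}$. Then
\[
\xi_{\omega'}=\pm L^n_{\sigma^{-n}\omega}\,\xi_{\sigma^{-n}\omega'}=\alpha\,\xi_\omega+\zeta,
\]
where $\|\zeta\|\le K_0e^{-2\kappa n}$ and $|\alpha|=|y_{\sigma^{-n}\omega}(\xi_{\sigma^{-n}\omega'})|$. Theorem~\ref{t.norm}(a) gives $|\alpha|\le1$. It also gives $|y_{\omega'}(\xi_\omega)|\le1$, so applying $y_{\omega'}$ to the last equation we obtain
\[
1\le|\alpha|+K_0^2e^{-2\kappa n}.
\]
Hence $\min_\pm\|\xi_\omega\pm\xi_{\omega'}\|\le(K_0+K_0^3)e^{-2\kappa n}$.

Now fix $l$ such that $\tau_v(B_R)\subseteq B$ for all $v\in\cA^l$. Apply the previous estimate at the points $\sigma^{-l}\omega$ and $\sigma^{-l}\omega'$, with $n-l$ in place of $n$, and use \eqref{e.extension}.
\end{proof}

\section{Contact sets}\label{s.contact}

\subsection{Definition and equivariance}

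We compactify the bundle of covectors, setting
\[
P\coloneqq\tilde M\times\mathbb P\big((\R^d)^*\oplus\R\big).
\]
Its points are written $q=(z,[\eta:t])$. Let $\dd$ be the distance of the product Riemannian metric, and let $Q_R$ be the compact set of points with $z\in B_R$.

The group $G$ acts analytically on $P$, by the dual action on $\eta$ and trivially on $t$. Let $F_a$ be the action of $\gamma_a^{-1}\tilde\Phi$, and let $F_{uv}\coloneqq F_v\circ F_u$. Explicitly,
\begin{equation}\label{e.F}
F_w^{-1}(z,[\eta:t])=\big(\tau_wz,\,[\eta A_w(z):t]\big).
\end{equation}

Almost every past $\theta=\omega^-$ defines an analytic function on $P$ and a hypersurface:
\[
\phi_\theta(z,[\eta:t])\coloneqq\frac{(\eta\,\xi_\omega(z))^2-t^2}{|\eta|^2+t^2},
\qquad
Z_\theta\coloneqq\phi_\theta^{-1}(0).
\]
Almost every future defines a pair of points $q_\pm(\omega^+)\coloneqq(x(\omega),[\pm\eta_\omega:1])$. Theorem~\ref{t.norm} says that, almost surely,
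\begin{equation}\label{e.incidence}
q_\pm(\omega^+)\in Z_{\omega^-},\qquad Z_{(\sigma\omega)^-}=F_{\omega_0}Z_{\omega^-},
\end{equation}
and that $F_{\omega_0}$ sends the pair $q_\pm(\omega^+)$ to the pair $q_\pm((\sigma\omega)^+)$.

Let $\mu_{\omega^+}$ be the conditional distribution of the past given the future $\omega^+$. Define
\[
c^0(\omega)\coloneqq\{q\in P: q\in Z_\theta\text{ for $\mu_{\omega^+}$-almost every }\theta\}.
\]
The \emph{contact set} of $\omega$ is
\begin{equation}\label{e.contact}
c(\omega)\coloneqq\bigcap_{j\ge0}F_{\omega_{[0,j)}}^{-1}\,c^0(\sigma^j\omega).
\end{equation}

Let $\cC$ be the space of closed subsets of $P$. For $R\ge R_0$, consider the pseudometric
\[
\dd_R(c,c')\coloneqq\sup_{q\in Q_R}\big|\min\{1,\dd(q,c)\}-\min\{1,\dd(q,c')\}\big|.
\]
These pseudometrics make $\cC$ a compact metrizable space, on which $G$ acts by homeomorphisms. We use its Borel structure.

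\begin{proposition}\label{p.contact}
The map $c\colon\Sigma\to\cC$ is measurable and depends only on the future. For almost every $\omega$:
\begin{enumerate}
\item if $\theta_1,\theta_2,\dots$ are independent samples of $\mu_{\omega^+}$, then almost surely $c^0(\omega)=\bigcap_iZ_{\theta_i}$;
\item the sets intersected in \eqref{e.contact} decrease with $j$, and $c(\sigma\omega)=F_{\omega_0}c(\omega)$;
\item $q_\pm(\omega^+)\in c(\omega)\subseteq Z_{\omega^-}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The set $c^0(\omega)$ is the zero set of
\[
q\mapsto\int\min\{1,|\phi_\theta(q)|\}\,d\mu_{\omega^+}(\theta).
\]
This function is continuous in $q$ and measurable in $\omega^+$. So $c^0$, and hence $c$, is a measurable function of the future with values in $\cC$.

Testing on a countable dense subset of $c^0(\omega)$, we see that $c^0(\omega)\subseteq Z_\theta$ for $\mu_{\omega^+}$-almost every $\theta$. Conversely, fix a countable base of $P$. Each point outside $c^0(\omega)$ lies in a basic open set that $Z_\theta$ misses with positive probability. Almost surely, every such basic set is missed by some $Z_{\theta_i}$. This proves (a).

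Almost surely, $\mu_{(\sigma\omega)^+}$ gives positive mass to the pasts that end in the letter $\omega_0$. Conditioned on this event, it is the image of $\mu_{\omega^+}$ under $\theta\mapsto\theta\omega_0$. By \eqref{e.incidence}, we get $F_{\omega_0}^{-1}c^0(\sigma\omega)\subseteq c^0(\omega)$, and (b) follows.

For (c), we have already seen that $c(\omega)\subseteq c^0(\omega)\subseteq Z_{\omega^-}$ almost surely. Since the pair $q_\pm$ depends only on the future, \eqref{e.incidence} gives $q_\pm(\omega^+)\in c^0(\omega)$. The equivariance of this pair then places it in every set of \eqref{e.contact}.
\end{proof}

Let $m\coloneqq c_*\mu$ be the distribution of the contact set. The following lemma is checked in Appendix~\ref{s.technical}.

\begin{lemma}\label{l.Lip}
For every $R\ge R_0$ and $a\in\cA$, the map $F_a\colon\cC\to\cC$ is Lipschitz with respect to $\dd_R$.
\end{lemma}

\subsection{The family of contact sets has dimension zero}

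\begin{theorem}\label{t.dim}
Let $R\ge R_0$, $\delta>0$ and $C>0$. For every sufficiently large $n$, there are at most $e^{\delta n}$ closed $\dd_R$-balls of radius $e^{-Cn}$ whose union has $m$-measure at least $1-\delta$.
\end{theorem}

\begin{proof}
\emph{Step 1: finitely many pasts suffice.}
By Proposition~\ref{p.contact}, the sets in \eqref{e.contact} decrease, and each is the common zero set of a family of analytic functions. By Noetherianity, their traces on $Q_{R+2}$ eventually stabilize. Fix $j$ such that they have stabilized by index $j$ with probability greater than $1-\delta/8$.

Consider the following experiment. Draw $\omega^+$, and put $w\coloneqq\omega_{[0,j)}$. Then draw $\theta_1,\theta_2,\dots$ independently from $\mu_{(\sigma^j\omega)^+}$. Each sequence with past $\theta_i$ and future $(\sigma^j\omega)^+$ has distribution $\mu$. For $k\ge1$, put
\[
\psi\coloneqq\sum_{i=1}^k(\phi_{\theta_i}\circ F_w)^2.
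\]
By Proposition~\ref{p.contact}(a) and Noetherianity again, we can fix $k$ such that $\psi^{-1}(0)$ and $c(\omega)$ agree in $Q_{R+2}$ with probability greater than $1-\delta/8$. By the \L ojasiewicz inequality, we can then fix $r$ such that, still with probability greater than $1-\delta/8$,
\begin{equation}\label{e.Loj}
\begin{gathered}
\psi=0\ \text{ on }c(\omega)\cap Q_{R+1},\\
\min\{1,\dd(q,c(\omega))\}^r\le r\,\psi(q)\ \text{ for all }q\in Q_{R+1}.
\end{gathered}
\end{equation}

\emph{Step 2: the recent parts of these pasts suffice.}
Let $U_n$ be the finite random variable that consists of $w$ and of the last $n$ letters of each of $\theta_1,\dots,\theta_k$. Choose $R'$ such that $F_v(Q_{R+1})\subseteq Q_{R'}$ for all $v\in\cA^j$. Apply Proposition~\ref{p.Holder} with parameters $R'$ and $\delta/(8k)$. Call an outcome of the experiment \emph{regular} if \eqref{e.Loj} holds and the $k$ sequences above belong to $\Sigma_n$. This happens with probability at least $1-\delta/4$.

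Take two regular outcomes with the same value of $U_n$, and distinguish the second by primes. Proposition~\ref{p.Holder} gives
\[
|\psi-\psi'|=O(e^{-2\kappa n})\quad\text{on }Q_{R+1}.
\]
By \eqref{e.Loj}, every point of $c\cap Q_{R+1}$ is within $O(e^{-2\kappa n/r})$ of $c'$, and vice versa. So for large $n$,
\begin{equation}\label{e.close}
\dd_R(c,c')\le e^{-\kappa n/r}.
\end{equation}

\emph{Step 3: the recent pasts carry little information.}
Given $\omega^+$, the word $w$ is known and the $k$ pasts are independent. By \eqref{e.Hn},
\[
H(U_n)-H(U_n\mid\omega^+)\le j\log b+kH_n-k\,nh=o(n).
\]
Fix any $\epsilon>0$. Call a regular outcome \emph{good} if
\[
\Prob(U_n\mid\omega^+)\le e^{\epsilon n}\Prob(U_n).
\]
By \eqref{e.info}, for large $n$ an outcome is good with probability at least $1-\delta/2$. Let $W$ be the set of futures given which the outcome is good with conditional probability at least $1/2$. Then $W$ has measure at least $1-\delta$.

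For $\omega^+\in W$, let $\mathcal U(\omega^+)$ be the set of values taken by $U_n$ on good outcomes with this future. Then
\[
\Prob\big(U_n\in\mathcal U(\omega^+)\big)\ge\tfrac12e^{-\epsilon n}.
\]
If the contact sets of two futures in $W$ are more than $e^{-\kappa n/r}$ apart, then their sets $\mathcal U$ are disjoint, by \eqref{e.close}. So a maximal $e^{-\kappa n/r}$-separated subset of $c(W)$ has at most $2e^{\epsilon n}$ elements. The closed balls of radius $e^{-\kappa n/r}$ about these elements cover $c(W)$.

The number $r$ was fixed before $\epsilon$. To finish, replace $n$ by $\lceil Crn/\kappa\rceil$ and take $\epsilon$ small enough.
\end{proof}

\subsection{Contact sets cannot store entropy}

\begin{proposition}\label{p.entropy}
Fix $n\ge1$. Let $(c_i,w_i)_{i\ge0}$ be a stationary process with values in $\cC\times\cA^n$, such that $c_0$ has distribution $m$ and $c_{i+1}=F_{w_i}c_i$. Then
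\[
\lim_{k\to\infty}\frac1kH(w_0,\dots,w_{k-1})\le H(w_0\mid c_0).
\]
\end{proposition}

\begin{proof}
Fix $\epsilon>0$. By the Stone--Weierstrass theorem, the functions on $\cC$ that are Lipschitz for some $\dd_R$ are dense in $L^1(m)$. We approximate the conditional distribution of $w_0$ given $c_0$ by such functions, after mixing it slightly with the uniform distribution. This gives $R$, $K$, and strictly positive probability vectors $p(\cdot\mid c)$ on $\cA^n$, such that each $\log p(w\mid\cdot)$ is $K$-Lipschitz for $\dd_R$ and
\[
\mathbf E\,[-\log p(w_0\mid c_0)]\le H(w_0\mid c_0)+\epsilon.
\]
Let $\Lambda\ge2$ be a Lipschitz constant for the maps $F_w$, $w\in\cA^n$ (Lemma~\ref{l.Lip}). By Theorem~\ref{t.dim}, for large $k$ there are at most $e^{\epsilon k}$ balls of radius $\epsilon K^{-1}\Lambda^{-k}$ that together have measure at least $1-\epsilon$. Let $J$ be the index of the first ball that contains $c_0$, and let $J\coloneqq0$ if there is none.

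The center $c^*$ of the $J$-th ball defines a probability distribution on $(\cA^n)^k$:
\[
p_J(v_0,\dots,v_{k-1})\coloneqq\prod_{i=0}^{k-1}p\big(v_i\mid F_{v_0\cdots v_{i-1}}c^*\big).
\]
Let $p_0$ be the uniform distribution. If $J\ne0$, then $\dd_R(c_i,F_{w_0\cdots w_{i-1}}c^*)\le\epsilon/K$ for all $i<k$, so
\[
-\log p_J(w_0,\dots,w_{k-1})\le\epsilon k-\sum_{i=0}^{k-1}\log p(w_i\mid c_i).
\]
Therefore
\begin{align*}
H(w_0,\dots,w_{k-1})&\le H(J)+\mathbf E\,[-\log p_J(w_0,\dots,w_{k-1})]\\
&\le(\epsilon k+\log2)+k\big(H(w_0\mid c_0)+2\epsilon\big)+\epsilon kn\log b.
\end{align*}
Divide by $k$, and let first $k\to\infty$ and then $\epsilon\to0$.
\end{proof}

\section{Rerouting a maximizing measure}\label{s.reroute}

\subsection{Flows}

Fix $n\ge1$. We regard a pair $e=(c,w)\in\cC\times\cA^n$ as an \emph{edge}, with source $s(e)\coloneqq c$ and target $t(e)\coloneqq F_wc$. An \emph{$n$-flow} is a probability measure $\nu$ on edges such that
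\[
s_*\nu=t_*\nu=m.
\]
For example, the distribution of $(c(\omega),\omega_{[0,n)})$ under $\mu$ is an $n$-flow.

Every $n$-flow defines a stationary Markov chain $(c_i,w_i)$. Given $c_i$, we draw $w_i$ from the conditional distribution of $\nu$, and move to $c_{i+1}=F_{w_i}c_i$. The concatenation of the words $w_i$ determines a $\sigma^n$-invariant measure $\bar\mu_\nu$ on $\Sigma$. Put
\[
\mu_\nu\coloneqq\frac1n\sum_{i=0}^{n-1}\sigma^i_*\bar\mu_\nu.
\]

\begin{proposition}\label{p.flow}
For every $n$-flow $\nu$, the measure $\mu_\nu$ is Lyapunov maximizing, and
\[
h(\mu_\nu)\le\tfrac1nH_\nu(w\mid c).
\]
\end{proposition}

\begin{proof}
The entropy bound is Proposition~\ref{p.entropy}.

Fix $\delta>0$. By Lusin's theorem, there are $K$ and a compact set $\cC_K\subseteq\cC$ with $m(\cC_K)\ge1-\delta$, each of whose elements equals $c(\omega)$ for some $\omega$ that satisfies Proposition~\ref{p.contact}(c) and
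\[
\sup_B|\xi_\omega|\le K,\qquad|\eta_\omega|\le K.
\]
For any $k$, with probability at least $1-2\delta$ both $c_0$ and $c_k$ belong to $\cC_K$. In that case write $c_0=c(\omega)$ and $c_k=c(\omega')$ with $\omega$, $\omega'$ as above, and let $v\coloneqq w_0\cdots w_{k-1}$. Then
\[
F_v^{-1}q_+(\omega'^+)\in F_v^{-1}c_k=c_0\subseteq Z_{\omega^-}.
\]
By \eqref{e.F}, with $z=x(\omega')$, this means that
\[
\big|\eta_{\omega'}\,A_v(z)\,\xi_\omega(\tau_vz)\big|=1.
\]
Hence $g(v)\ge-2\log K$. On the remaining event, $g(v)\ge-C_0kn$ by \eqref{e.g}. Since $\delta$ is arbitrary,
\[
\liminf_{k\to\infty}\frac1{kn}\int g(\omega_{[0,kn)})\,d\bar\mu_\nu\ge0.
\]
For $0\le i<n$, \eqref{e.g} gives $g(\omega_{[i,i+kn)})\ge g(\omega_{[0,(k+1)n)})-C_0n$. So the same inequality holds with $\mu_\nu$ in place of $\bar\mu_\nu$. By Proposition~\ref{p.growth}, $\chi_1(\mu_\nu)\ge0=\beta$.
\end{proof}

\subsection{Proof of Theorem~\ref{t.approx}}

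We need the theorem of Ornstein and Weiss \cite{OW} (see also \cite{CFW}). If a countable amenable group acts on a standard probability space and preserves the measure class, then on a conull set the orbit relation is an increasing union of Borel equivalence relations with finite classes. We apply it to the action of $G$ on $\cC$ (Lemma~\ref{l.amenable}). As the measure we take a convex combination, with positive weights, of all the translates of $m$.

Fix $\epsilon>0$ and $l\ge1$. Call a word \emph{typical} if each word $u$ of length $l$ occurs in it with a frequency within $\epsilon$ of $\mu[u]$. Let $n$ be large, and let $\nu$ be the distribution of $(c(\omega),\omega_{[0,n)})$ under $\mu$.

\medskip\noindent\emph{Step 1: good edges.}
For an edge $e=(c,w)$, let $p^+(e)$ be the conditional probability of $w$ given the source $s(e)$. Let $p^-(e)$ be the conditional probability of $w$ given the target $t(e)$.

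Proposition~\ref{p.entropy}, applied to the process $(c(\sigma^{in}\omega),\omega_{[in,(i+1)n)})$, gives $H_\nu(w\mid s)\ge nh$. The target $c(\sigma^n\omega)$ is a function of $(\sigma^n\omega)^+$, so \eqref{e.Hn} gives $H_\nu(w\mid t)\ge nh$. Since $H_\nu(w)=nh+o(n)$, inequality \eqref{e.info} yields
\[
\int\bigg|\log\frac{p^\pm(e)}{\mu[w]}\bigg|\,d\nu=o(n).
\]
Combining this with the ergodic theorem, we can fix an arbitrarily large $n$ such that, outside a set of edges of measure less than $\epsilon$,
\begin{equation}\label{e.good}
w\text{ is typical}\quad\text{and}\quad0<p^-(e)\le e^{\epsilon n}p^+(e).
\end{equation}
The source and the target of an edge lie in one $G$-orbit. By the Ornstein--Weiss theorem, there is then a Borel equivalence relation $\mathcal R$ on $\cC$ with finite classes such that the set
\[
\cE\coloneqq\{e:\text{\eqref{e.good} holds and $s(e)$, $t(e)$ are $\mathcal R$-equivalent}\}
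\]
satisfies $\nu(\cE)\ge1-\epsilon$.

\medskip\noindent\emph{Step 2: passing to forests.}
The quotient $\cC/\mathcal R$ is a standard Borel space. Disintegrate $m$ over it, into probability measures $m_Y$ on the finite classes $Y$. The restriction of $\nu$ to $\cE$ then disintegrates into weights $\nu_Y(e)$. They can be computed from the source or from the target:
\[
\nu_Y(e)=m_Y(s(e))\,p^+(e)=m_Y(t(e))\,p^-(e).
\]
So for almost every $Y$, every edge of positive weight satisfies
\begin{equation}\label{e.comparable}
m_Y(s(e))\le e^{\epsilon n}\,m_Y(t(e)).
\end{equation}

These edges form a finite bipartite multigraph. Its two sides are copies of $Y$, one for sources and one for targets. Consider all nonnegative weightings of its edges that have the same sum as $\nu_Y$ at every vertex. They form a nonempty compact polytope. Order the edges in a Borel way, and let $\nu_Y'$ be the lexicographically largest weighting. It is an extreme point of the polytope, and it depends measurably on $Y$.

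The support of $\nu'_Y$ contains no cycle. Indeed, a cycle would have even length, so we could add and subtract a small weight alternately along it, in either of two opposite ways. This would contradict extremality. So the support is a finite forest. After choosing a root in each tree, we can assign to every edge its endpoint that is farther from the root, and this assignment is injective. Split the edges according to whether they are assigned their source or their target. By \eqref{e.comparable},
\begin{equation}\label{e.forest}
\sum_{e\in\operatorname{supp}\nu_Y'}m_Y(s(e))\le1+e^{\epsilon n}.
\end{equation}

\medskip\noindent\emph{Step 3: the new measure.}
Let $\nu'$ agree with $\nu$ outside $\cE$, and on $\cE$ let it be the integral of the weights $\nu_Y'$. The sums at sources and targets have not changed. So $\nu'$ is an $n$-flow, and $\nu'(\cE)=\nu(\cE)\ge1-\epsilon$.

Let $D(c)$ be the number of edges of the forest that have source $c$. By \eqref{e.forest}, $\int D\,dm\le1+e^{\epsilon n}$. We condition on whether the edge lies in $\cE$, and then use Jensen's inequality:
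\begin{align*}
H_{\nu'}(w\mid c)&\le\log2+\epsilon n\log b+\int\log(1+D)\,dm\\
&\le\log2+\epsilon n\log b+\log(2+e^{\epsilon n}).
\end{align*}
By Proposition~\ref{p.flow}, the measure $\mu_{\nu'}$ is Lyapunov maximizing and, if $n$ was chosen large enough,
\[
h(\mu_{\nu'})\le\epsilon\,(2+\log b).
\]
Finally, the word of an edge is typical with $\nu'$-probability at least $1-\epsilon$. So for every word $u$ of length $l$,
\[
\big|\mu_{\nu'}[u]-\mu[u]\big|\le2\epsilon+l/n.
\]
Since $\epsilon$ and $l$ are arbitrary and $n$ is arbitrarily large, this proves Theorem~\ref{t.approx}, and with it Theorem~\ref{t.main}.\qed

\section{Applications}\label{s.app}

In this section $T$ is any analytic expanding map of a closed manifold $M$.

\begin{corollary}\label{c.Birkhoff}
If $f\colon M\to\R$ is analytic, then $\int f\,d\mu$ attains its maximum over invariant measures at an ergodic measure of zero entropy. In particular, no measure of positive entropy is the unique maximizing measure of an analytic function.
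\end{corollary}

\begin{proof}
Apply Theorem~\ref{t.main} to the one-dimensional cocycle $e^f$.
\end{proof}

\begin{corollary}\label{c.derivative}
Let $1\le k\le\dim M$. The sum of the $k$ largest Lyapunov exponents of $DT$ attains its maximum at an ergodic measure of zero entropy. The sum of the $k$ smallest exponents attains its minimum at such a measure.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{t.main} to $\Lambda^kDT$, and to its inverse transpose acting on $\Lambda^kT^*M$.
\end{proof}

\begin{corollary}\label{c.generic}
Let $\mathcal B$ be a separable Banach space of analytic functions that embeds continuously and densely in $C^0(M)$. Let $\Phi$ be an analytic cocycle. For $f$ in a dense $G_\delta$ subset of $\mathcal B$, the cocycle $e^f\Phi$ has a unique Lyapunov maximizing measure, and this measure has zero entropy.
\end{corollary}

\begin{proof}
Generic uniqueness is standard (compare \cite{Jenkinson,LinTian}). The function $f\mapsto\beta(e^f\Phi)$ is convex and continuous on $\mathcal B$, and each element of $\cM_{\max}(e^f\Phi)$ is a subgradient at $f$. By Mazur's theorem, the subgradient is unique on a dense $G_\delta$ set. Distinct measures give distinct functionals on $\mathcal B$, so on this set the maximizing measure is unique. Its entropy is zero by Theorem~\ref{t.main}.
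\end{proof}

\appendix

\section{Appendix: Proofs of the auxiliary results}\label{s.technical}

The domain $\Omega$ has finite intrinsic diameter. So for $|w|=n\ge1$, any two points of $\tau_w(\Omega)$ are joined by a path of length $O(\lambda_1^n)$ inside a fixed compact subset of $\Omega$. By the Cauchy estimates,
\begin{equation}\label{e.osc}
|\zeta(z)-\zeta(z')|=O(\lambda_1^n\|\zeta\|)\quad\text{for all $\zeta\in\cH$ and $z,z'\in\tau_w(\Omega)$.}
\end{equation}

\subsection{Growth of the operators}

\begin{proof}[Proof of Proposition~\ref{p.growth}]
Fix $N$, and cut the word $\omega_{[0,kN)}$ into blocks $u_0,\dots,u_{k-1}$ of length $N$. For $z\in\Omega$, the matrix $A_{\omega_{[0,kN)}}(z)$ is the product of the matrices $A_{u_i}(z_i)$, where $z_i\coloneqq\tau_{u_{i+1}\cdots u_{k-1}}(z)$. The point $z_i$ is joined to $x(\sigma^{(i+1)N}\omega)$ by a path in $\Omega$ of length $O(\lambda_1^{(k-1-i)N})$. The finitely many functions $\log\|A_u\|$, $u\in\cA^N$, are Lipschitz along paths in $\Omega$. Summing a geometric series, we find a constant $C_N$, independent of $k$ and $\omega$, such that
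\[
g(\omega_{[0,kN)})\le C_N+\sum_{i=0}^{k-1}\log\|A^N(\sigma^{iN}\omega)\|.
\]
Take the supremum over $\omega$, divide by $kN$, and let first $k$ and then $N$ tend to infinity. By \eqref{e.beta} and \eqref{e.g}, we get $\max_{|w|=n}g(w)\le o(n)$. The bound on spectral radii follows from \eqref{e.g} and Gelfand's formula. Integrating against $\nu$, instead of taking the supremum, gives the last assertion.
\end{proof}

\subsection{The top Oseledets space}

\begin{proof}[Proof of Proposition~\ref{p.Oseledets}]
For almost every $\omega$, the vectors $v\in\R^d$ with negative forward exponent under $A^n(\omega)$ form a hyperplane $E(\omega)$. It depends only on $\omega^+$. Let $\mathcal K_\omega\subset\cH$ be the closed hyperplane of sections with $\zeta(x(\omega))\in E(\omega)$. Note that
\[
(L^n_\omega\zeta)(x(\sigma^n\omega))=A^n(\omega)\,\zeta(x(\omega)).
\]
Together with Proposition~\ref{p.growth}, this shows that the operator cocycle has top exponent $0$, and that every $\zeta\notin\mathcal K_\omega$ has exponent $0$.

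Now let $\zeta\in\mathcal K_\omega$ be a unit vector, and put $\zeta_n\coloneqq L^n_\omega\zeta$. Fix $\chi\in(\chi_2(\mu),0)$. For large $n$, uniformly in $\zeta$,
\[
\|\zeta_n\|\le e^{o(n)}\quad\text{and}\quad|\zeta_n(x(\sigma^n\omega))|\le e^{\chi n}.
\]
Let $v\coloneqq\omega_{[n,2n)}$. The set $\tau_v(\Omega)$ contains $x(\sigma^n\omega)$. By \eqref{e.osc} and Proposition~\ref{p.growth},
\[
\|L^{2n}_\omega\zeta\|=\|L_v\zeta_n\|\le e^{o(n)}\big(e^{\chi n}+\lambda_1^n\big).
\]
So there is $\kappa>0$ such that $\|L^n_\omega|_{\mathcal K_\omega}\|\le e^{-3\kappa n}$ for all large $n$.

We now use the multiplicative ergodic theorem for injective compact operators over an invertible ergodic system \cite{Mane,LianLu}. It provides a measurable invariant splitting of $\cH$ into two parts. One is a finite-dimensional space whose nonzero vectors have the top exponent. The other is the space of vectors with smaller exponent. Here the latter is $\mathcal K_\omega$, so the former is a line.

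Choose measurably a unit vector $\hat\xi_\omega$ in this line. Let $\hat y_\omega$ be the functional with kernel $\mathcal K_\omega$ that takes the value $1$ at $\hat\xi_\omega$, and define $\rho$ by (a). The function $\log|\rho|$ is bounded above and its Birkhoff averages tend to $0$, so it is integrable with mean zero. We have obtained (a), (b), (d), and the second half of (c).

For the first half of (c), write
\[
L^n_{\sigma^{-n}\omega}=\rho(\sigma^{-n}\omega)\cdots\rho(\sigma^{-1}\omega)\;\hat\xi_\omega\otimes\hat y_{\sigma^{-n}\omega}+L^n_{\sigma^{-n}\omega}(I-\Pi_{\sigma^{-n}\omega}).
\]
By stationarity, with probability tending to $1$, the first term has norm at least $e^{-\kappa n}$ and the second has norm at most $e^{-2\kappa n}$. Hence the major axis of the image of the unit ball under $L^n_{\sigma^{-n}\omega}$ converges in probability to $\R\hat\xi_\omega$. This axis depends only on $\omega^-$.
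\end{proof}

\subsection{The action on closed sets}

\begin{proof}[Proof of Lemma~\ref{l.Lip}]
Let $\Lambda\ge1$ bound the derivative of $F_a$ on $Q_{R+1}$. Put $\delta\coloneqq\dd_R(c,c')$; we may assume that $\delta<1$. Let $q\in Q_R$ satisfy $\dd(q,F_ac)<1$, and let $q_1$ be a nearest point of $F_ac$. Then $q_1\in Q_{R+1}$, so $F_a^{-1}q_1\in c\cap Q_R$ by \eqref{e.absorb}. This last point is joined to $c'$ by a path of length at most $\delta$, which stays in $Q_{R+1}$. Hence
\[
\dd(q,F_ac')\le\dd(q,F_ac)+\Lambda\delta.
\]
By symmetry, $\dd_R(F_ac,F_ac')\le\Lambda\delta$.
\end{proof}

\section{Appendix: Examples and open cases}\label{s.examples}

The first example shows that analyticity cannot be weakened to smoothness.

\begin{example}\label{ex.smooth}
There are uniquely ergodic subshifts of positive entropy \cite{HahnKatz}. Using expansions in a suitable base $b$, we obtain a compact set $Y\subset\R/\Z$ that is invariant under $x\mapsto bx$ and carries exactly one invariant measure, of positive entropy. Let $f\le0$ be a $C^\infty$ function whose zero set is $Y$. The measure on $Y$ is the only maximizing measure of $f$.
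\end{example}

Nor can one replace ``zero entropy'' by ``periodic''. For suitable $t$, the function $\cos2\pi(x-t)$ over the doubling map has a unique maximizing measure, which is Sturmian and not periodic \cite{Bousch}. The next example shows that in general one cannot expect \emph{all} maximizing measures to have zero entropy.

\begin{example}\label{ex.torus}
Let $T(x,y)\coloneqq(2x,2y)$ on $\R^2/\Z^2$, and let $f(x,y)\coloneqq\cos2\pi y$. This function is not cohomologous to a constant. Its maximizing measures are the invariant measures on the circle $y=0$, and one of them has entropy $\log2$.
\end{example}

Two neighboring problems are not settled by our argument.

The first concerns one-step cocycles, that is, products of finitely many fixed matrices. Bochi \cite[\S3]{BochiICM} asks whether a unique Lyapunov maximizing measure has zero entropy in that case too. A one-step cocycle is only piecewise analytic over an expanding map. The role of $G$ would be played by the group generated by the matrices, which need not be amenable, and Section~\ref{s.reroute} no longer applies.

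The second concerns invertible dynamics. We used the fact that a future acts on sections through a single point of the finite-dimensional manifold $P$. For an Anosov diffeomorphism, a future determines a function on a whole stable leaf, and the facts of Subsection~\ref{ss.analytic} are not available.

\begin{question}
Does every analytic cocycle over a transitive analytic Anosov diffeomorphism have a Lyapunov maximizing measure of zero entropy?
\end{question}

\end{document}
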